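\documentclass[11pt]{amsart}
\usepackage{geometry,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}\newcommand{\F}{\mathbb F}\newcommand{\A}{\mathbb A}
\newcommand{\G}{\mathbf G}\newcommand{\OO}{\mathcal O}\newcommand{\U}{\mathcal U}
\newcommand{\V}{\mathcal V}\newcommand{\K}{\mathcal K}\newcommand{\FF}{\mathcal F}
\newcommand{\Y}{\mathcal Y}\newcommand{\X}{\mathcal X}
\newcommand{\SL}{\mathrm{SL}}\newcommand{\SSS}{\mathfrak S}\newcommand{\J}{\mathfrak J}
\DeclareMathOperator{\rank}{rank}\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Sing}{Sing}\DeclareMathOperator{\tr}{tr}

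\begin{document}
\title{Linnik's problem under non-homogeneous constraints}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove two equidistribution theorems of Linnik type for sets of integral points which carry no transitive group action.

The first is a Hardy--Littlewood formula, with a power saving, for polynomial equations in the norm one group of a division algebra of large degree. This group is a cocompact lattice in $\SL_n(\R)$. The formula holds for every nonsingular system of forms and for every linear system, and it yields a Hasse principle and a prime number theorem.

The second says that Hecke orbits at a prime $p$, on any semisimple group, are orthogonal to trace functions modulo $p$. It extends a theorem of Fouvry, Kowalski and Michel from $\mathrm{GL}_2$ to arbitrary rank and to compact quotients.
\end{abstract}
\maketitle

\section{Introduction}

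\subsection{Linnik type problems}
Given an integral polynomial $P$, Linnik's problem \cite{Lin} asks how the integral points of the level set $P=T$ are distributed as $T\to\infty$. Bersudsky and Shapira \cite{BS} posed the problem with an arithmetic group in place of $\Z^d$. They solved it in $\SL_d(\Z)$ for the polynomial $Q((g^t)^{-1}\mathbf e_d)$, where $Q$ is a suitable quadratic form, and they also followed the reductions of the points modulo a fixed integer.

Two features of their setting are essential to the dynamical proof. The level sets are orbits of a group, and the modulus stays fixed while the level grows. Below we drop each of these in turn.

\subsubsection{Linnik type problem in a cocompact lattice}
Let $D$ be a central division algebra over $\Q$ of degree $n$, with $D\otimes\R=M_n(\R)$. Let $\OO\subset D$ be an order, and let $\Gamma\le\OO^\times$ be the group of elements of reduced norm one. This is a cocompact lattice in $\SL_n(\R)$, so it contains no nontrivial unipotent element. After rescaling, large elements of $\Gamma$ approach the set of singular matrices. We put
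\[
\U=\{z\in M_n(\R):\rank z\ge n-1\},\qquad \V=\{z\in M_n(\R):\rank z=n-1\}.
\]

\begin{thm}\label{thm:intro1}
Let $P$ be a nonsingular integral form of degree $k\ge2$ on $\OO$, and let $n\ge700k4^k$. There are $\delta>0$ and a measure $\mu_P$ on $\V\cap\{P=1\}$ such that for $W\in C_c^\infty(\U)$ and $T\in\Z_{>0}$,
\[
T^{1-(n^2-n)/k}\sum_{\gamma\in\Gamma,\ P(\gamma)=T}W(T^{-1/k}\gamma)=\SSS(T)\,\mu_P(W)+O_W(T^{-\delta}).
\]
Here $\SSS(T)$ is the product of the $p$-adic densities of solutions.
\end{thm}

For linear equations no hypothesis on the coefficients is needed. We write $\OO_p^1$ for the norm one group of $\OO\otimes\Z_p$.

\begin{thm}\label{thm:intro2}
Let $L\subset D$ be a rational affine subspace of codimension $R\ge1$, and let $n\ge164R^3$. Suppose that for each prime $p$, the subspace $L\otimes\Q_p$ meets $\OO_p^1$ transversally at some point. Then for large $X$ there are $\gg X^{n^2-n-R}$ elements of $\Gamma\cap L$ of norm at most $X$.
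\end{thm}

Both statements follow from Theorem \ref{thm:A}, which treats systems of equations and includes congruence conditions. Corollary \ref{cor:primes} counts the $\gamma\in\Gamma$ with $P(\gamma)$ prime.

\subsubsection{Congruences whose modulus is the level}
Linnik's problem for the determinant amounts to the equidistribution of Hecke orbits. For a prime $p$ the orbit of $\Z^d$ consists of the unimodular lattices
\[
\Lambda_y=p^{-1/d}\{v\in\Z^d: v\cdot y\equiv0\bmod p\},\qquad y\in\mathbb P^{d-1}(\F_p).
\]
Each residue class $y$ now holds a single point, so the classes cannot be examined one at a time. We show that the position of $\Lambda_y$ is nevertheless independent of algebraic conditions on $y$. Here is an example.

\begin{thm}\label{thm:intro3}
Let $F$ be an integral form of even degree in $d\ge2$ variables which is not a square over $\overline\Q$. As $p\to\infty$, the lattices $\Lambda_y$ with $F(y)$ a nonzero square in $\F_p$ equidistribute in the space of unimodular lattices. The error is $O(p^{-\delta})$ for each smooth compactly supported test function.
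\end{thm}

The general statement is Theorem \ref{thm:B}. It allows any semisimple group, any Hecke operator at $p$, and any trace function on a flag variety.

\subsection{On earlier work}
Linnik's problem for polynomials with homogeneous level sets has a long history; see \cite{GO,EO}, and \cite{DRS,EM} for a fixed level. The paper \cite{BS} grew out of the work of Aka, Einsiedler and Shapira on orthogonal lattices \cite{AES1,AES2}. Later progress in that circle includes \cite{ERW,ELMW,BBR}. All of it concerns orbits of algebraic groups.

Much less has been published on subvarieties of a group that are not orbits. There are upper bounds \cite{GN,OS}, and sieve results on almost prime and power-free values \cite{BGS,NS,BG}. Bourgain and Kontorovich \cite{BK} represent almost all integers by a linear form on a thin orbit. We know of no earlier asymptotic formula for general equations on a cocompact lattice. Birch's theorem \cite{Bi} cannot be applied directly, since the reduced norm has degree $n$ in only $n^2$ variables and is singular in codimension four.

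Fouvry, Kowalski and Michel \cite{FKM} proved that Hecke orbits on modular curves are orthogonal to trace functions, with a much better exponent than ours. Their proof uses Fourier expansions and the Kuznetsov formula. The case $d=2$ of Theorem \ref{thm:intro3} is due to them.

\subsubsection{The method}
Both proofs multiply by small lattice elements, although this destroys the constraint being studied.

For Theorem \ref{thm:A} we factor $\gamma=xy$. This is Vinogradov's bilinear method, used on orbits in \cite{BK}. A ball in $\Gamma$ has density $X^{-n}$ in the corresponding ball of $\OO$, whereas Weyl differencing in $n^2$ variables can save $X^{-cn^2}$. Hence $x$ and $y$ may be allowed to range over all of $\OO$. Near rational frequencies even the loss $X^n$ is too large, and we reduce it by factoring a second time.

For Theorem \ref{thm:B} we adapt Sarnak's deduction of M\"obius disjointness from Chowla's conjecture \cite{Sa}, with high moments as in Burgess's method. Translates of a trace function are nearly independent, while a Hecke point has only polynomially many possible itineraries.

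\begin{rem*}
The degree $n$ has to be large, and the proof of Theorem \ref{thm:A} does not extend to orthogonal groups, whose balls are too sparse. Neither theorem contains the results of \cite{BS}. Nor do we obtain a polynomial rate for orthogonal lattices in dimension three, the case left aside there.
\end{rem*}

\subsection{Structure of the paper}
\begin{itemize}
\item Section \ref{sec:conv} fixes notation and hypotheses.
\item Section \ref{sec:main} states Theorems \ref{thm:A} and \ref{thm:B} and derives the results above.
\item Sections \ref{sec:prod}--\ref{sec:proofA} prove Theorem \ref{thm:A}. The central estimate is Proposition \ref{prop:weyl}, a Weyl inequality on $\Gamma$.
\item Section \ref{sec:proofB} proves Theorem \ref{thm:B} and is independent of Sections \ref{sec:prod}--\ref{sec:proofA}.
\end{itemize}

\section{Some conventions, standing assumptions and basic facts}\label{sec:conv}

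We write $e(t)=e^{2\pi it}$. Matrices carry the operator norm, and $s_1(z)\ge\dots\ge s_n(z)$ are the singular values of $z$. On $\R^R$ we use the maximum norm $|\cdot|$, and $\langle\alpha\rangle$ is the distance from $\alpha$ to $\Z^R$. For a form $F$, we let $\Sing F$ be the complex affine variety $\nabla F=0$. A basis identifies $\OO$ with $\Z^{n^2}$. Implied constants may depend on all fixed data, including test functions.

\subsection*{Standing Assumption}
\emph{The objects $D,\OO,\Gamma$ are as in the introduction, and $P=(P_1,\dots,P_R)$ is a system of integral forms of degree $k$ on $\OO$ satisfying one of the following.}
\begin{itemize}
\item[(L)] \emph{$k=1$, the $P_i$ are linearly independent, and $n\ge164R^3$.}
\item[(H)] \emph{$k\ge2$, and $\Sing(\lambda\cdot P)$ has codimension at least $26\cdot2^k\sqrt k\,R\,n^{3/2}$ for every $\lambda\in\C^R\smallsetminus\{0\}$.}
\end{itemize}

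If the $P_i$ define a smooth projective complete intersection, then $\dim\Sing(\lambda\cdot P)\le R-1$. Indeed, $\lambda\cdot P$ vanishes on this cone, and $R-1$ further equations cut it down to the origin. So (H) holds for such systems once $n\ge700k4^kR^2$. Conversely (H) forces $n\ge676k4^kR^2$. We put $A=R+2$ and note that $n\ge2kA$ in both cases.

\subsection{Measures}
Let $G=\SL_n(\R)$. The determinant is a submersion on $\U$, so Lebesgue measure disintegrates there as $d\omega_t\,dt$, with $\omega_t$ carried by $\{\det=t\}$. The measure $\omega_1=dg$ is a Haar measure on $G$. We scale Lebesgue measure so that $\Gamma\backslash G$ has volume one, and we write $\omega=\omega_0$, a measure on $\V$. For $C,Y\ge1$ put
\[
\U_C=\{z: s_1(z)\le C,\ s_{n-1}(z)\ge1/C\},\qquad\Gamma_C(Y)=\Gamma\cap Y\U_C .
\]
If $\Psi$ is supported in $\U_C$, then
\begin{equation}\label{eq:scale}
\int_G\Psi(g/X)\,dg=X^{n^2-n}\int\Psi\,d\omega_{X^{-n}}=X^{n^2-n}\Big(\int\Psi\,d\omega+O\big(X^{-n}\|\Psi\|_{C^1}\big)\Big).
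\end{equation}
The $\Gamma$-translates of a small ball in $G$ are disjoint, so
\begin{equation}\label{eq:count}
|\Gamma_C(Y)|\ll Y^{n^2-n}.
\end{equation}

Let $m_f=\prod_pm_p$ be the Haar probability measure on $\widehat\Gamma=\prod_p\OO_p^1$. By strong approximation \cite[Theorem 7.12]{PR}, $\Gamma$ is dense in $\widehat\Gamma$. We write $\Gamma(q)=\Gamma\cap(1+q\OO)$.

\section{The main results}\label{sec:main}

\subsection{Statistics of the level sets}

\begin{thm}\label{thm:A}
Let $W\in C_c^\infty(\U)$, and let $w$ be a locally constant function on $\widehat\Gamma$. The measures $P_*(W\omega)$ on $\R^R$ and $P_*(w\,m_f)$ on $\widehat\Z^R$ have continuous densities $\J_W$ and $\SSS_w$. There is $\delta>0$, independent of $W$ and $w$, such that uniformly in $X\ge1$ and $T\in\Z^R$,
\[
\sum_{\gamma\in\Gamma,\ P(\gamma)=T}W(\gamma/X)\,w(\gamma)=X^{n^2-n-kR}\Big(\J_W(T/X^k)\,\SSS_w(T)+O(X^{-\delta})\Big).
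\]
For $w=1$ we have $\SSS_1=\prod_p\sigma_p$, where $\sigma_p$ is the continuous density of $P_*m_p$, and $\sigma_p=1+O(p^{-2})$ uniformly.
\end{thm}

By the implicit function theorem, $\sigma_p(T)>0$ if $P|_{\OO_p^1}$ is a submersion at some point of the fiber over $T$. In the same way $\J_W(t)>0$ if $W\ge0$ is positive at a regular point of $P|_\V$ above $t$.

Theorem \ref{thm:intro1} is the case $R=1$, $w=1$, $X=T^{1/k}$, with $\mu_P(W)=\J_W(1)$.

\begin{proof}[Proof of Theorem \ref{thm:intro2}]
Write $L=\{P=T\}$ with $P$ as in (L). The hypothesis gives $\SSS_1(T)>0$. Since $\J_W$ is continuous, it remains to find a regular zero of $P|_\V$, which we may then scale into the unit ball.

Let $\mathcal N$ be the space of real matrices with last column zero. A nonzero linear form $\tr(\xi z)$ vanishing on $\mathcal N$ has $\rank\xi=1$. By Lemma \ref{lem:linear} below, no nonzero combination of the $P_i$ is of this kind, so $P|_{\mathcal N}$ is onto. Its kernel has codimension $R<n$ in $\mathcal N$. A linear space of $n\times(n-1)$ matrices of rank at most $n-2$ has dimension at most $n(n-2)$ by \cite{Fl}. Hence the kernel contains a matrix of rank $n-1$. Near that matrix $\mathcal N\subset\V$, so it is a regular zero.
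\end{proof}

\begin{cor}\label{cor:primes}
Let $R=1$, let $W\in C_c^\infty(\U)$ be supported in $\{P>0\}$, and let $\Lambda$ be the von Mangoldt function. Then
\[
\lim_{X\to\infty}X^{n-n^2}\sum_{\gamma\in\Gamma}\Lambda(P(\gamma))\,W(\gamma/X)=\omega(W)\prod_p\frac{m_p\{\gamma:p\nmid P(\gamma)\}}{1-1/p}.
\]
\end{cor}

\begin{proof}
By Theorem \ref{thm:A}, the expression under the limit is
\[
X^{-k}\sum_T\Lambda(T)\J_W(T/X^k)\SSS_1(T)+O(X^{-\delta}).
\]
The functions $\J_W$ and $\SSS_1$ are continuous. By the prime number theorem in progressions, the sum tends to $\int\J_W$ times the mean of $\SSS_1$ over $\widehat\Z^\times$. That mean is the stated product.
\end{proof}

\subsection{Statistics of twisted Hecke orbits}\label{subsec:hecke}
Let $\G$ be a connected semisimple group over $\Q$, and let $\K=\prod_v\K_v$ be a compact open subgroup of $\G(\A_f)$. Put $\X=\G(\Q)\backslash\G(\A)/\K$. Fix a base point $[g]\in\X$, represented so that $g_p=1$ for almost all $p$.

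For a large prime $p$, the group $\G$ has good reduction and $\K_p=\G(\Z_p)$. Each $a\in\G(\Q_p)$ defines the Hecke orbit $\{[gua]:u\in\K_p\}$. Let $\mathbf P$ be a proper parabolic subgroup of $\G_{\F_p}$, and let $\Y=\G/\mathbf P$, with its anticanonical projective embedding. The map $u\mapsto u\mathbf P$ sends Haar measure on $\K_p$ to the uniform measure on $\Y(\F_p)$. When $a$ is minuscule and $\mathbf P$ is the associated parabolic, $\Y(\F_p)$ parametrizes the orbit.

\begin{defn}\label{def:trace}
Let $U\subset\Y$ be a dense open subset. Let $\FF$ be a lisse $\overline\Q_\ell$-sheaf on $U$, with $\ell\ne p$, which is pure of weight $0$, geometrically irreducible and geometrically nontrivial. Its \emph{trace function} $t:\Y(\F_p)\to\C$ is the trace of Frobenius on $U(\F_p)$, extended by zero.

We say that $t$ has \emph{complexity at most $c$} if three quantities are at most $c$: the rank of $\FF$; the complexity of its extension by zero in the sense of \cite{QST}; and the degree of some hypersurface containing $\Y\smallsetminus U$ but not $\Y$.
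\end{defn}

\begin{thm}\label{thm:B}
There is $\delta=\delta(\G,\K,g)>0$ with the following property. Let $\varphi\in C_c^\infty(\X)$ and $c\ge1$. For all large $p$, all $a\in\G(\Q_p)$, all $\mathbf P$, and all trace functions $t$ on $\Y$ of complexity at most $c$,
\[
\int_{\K_p}t(u\mathbf P)\,\varphi([gua])\,du\ll_{\varphi,c}p^{-\delta}.
\]
\end{thm}

The group $\G(\R)$ may be compact. Thus the theorem applies, for instance, to Hecke points on spheres and to Kneser neighbors of a definite lattice.

\begin{proof}[Proof of Theorem \ref{thm:intro3}]
Take $\G=\mathrm{PGL}_d$ and $\Y=\mathbb P^{d-1}$. Off the hypersurface $F=0$, which contains $O(p^{d-2})$ points, the condition on $y$ has indicator function $\frac12(1+t(y))$. Here $t(y)$ is the Legendre symbol of $F(y)$. It is the trace function of a Kummer sheaf of bounded complexity, which is geometrically nontrivial for large $p$.

The term $1$ is handled by the effective equidistribution of Hecke points \cite{COU}. The term $t$ is handled by Theorem \ref{thm:B}. Finally, the mean of $t$ is $O(p^{-1/2})$ by Weil's bound.
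\end{proof}

\section{Products in the lattice}\label{sec:prod}

For $z\in\U$, let $E_z$ be the orthogonal projection onto the span of left singular vectors belonging to $s_1(z),\dots,s_{n-1}(z)$. It is unique, and smooth in $z$, where $s_n(z)<s_{n-1}(z)$. Elsewhere we make any choice. For $M\ge1$ put
\[
h(z,M)=M\big(E_z+M^{-n}(1-E_z)\big)\in G .
\]

\subsection{An upper bound in small cells}

\begin{lem}\label{lem:cell}
Let $q\in\Z_{>0}$ and $\tau\ge1$ with $q\tau\le Y$. A subset of $\Gamma_C(Y)$ of diameter $O(Y/\tau)$, whose elements are congruent modulo $q\OO$, has $O\big((Y/q\tau)^{n^2-n}\tau^n\big)$ elements.
\end{lem}

\begin{proof}
Let $M=q\tau$ and $\gamma\in\Gamma_C(Y)$. By cocompactness, $h(\gamma,M)=\gamma'u$ with $\gamma'\in\Gamma$ and $u$ in a fixed compact set. The matrix $h(\gamma,M)^{-1}\gamma$ has singular values $s_i(\gamma)/M$ for $i<n$, together with $M^{n-1}s_n(\gamma)\asymp(M/Y)^{n-1}$. Hence, for some $C'$,
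\[
\gamma=\gamma'\gamma'',\qquad\gamma'\in\Gamma_{C'}(M),\quad\gamma''\in\Gamma_{C'}(Y/M).
\]
By \eqref{eq:count} there are $O((Y/M)^{n^2-n})$ choices for $\gamma''$. Fix one, and suppose that $\gamma_1'\gamma''$ and $\gamma_2'\gamma''$ both lie in our subset. Since $\gamma''$ is a unit, $\xi=(\gamma_1'-\gamma_2')/q$ lies in $\OO$. We have $\|\xi\|\ll\tau$ and $\|\xi\gamma''\|\ll Y/M$, and the second bound gives $\|\xi E_{\gamma''}\|\ll1$. So $\xi$ is bounded in $n^2-n$ directions and is $O(\tau)$ in the remaining $n$. This region is covered by $O(\tau^n)$ unit balls.
\end{proof}

\subsection{Reduction to bilinear sums}
From now until the end of Section \ref{sec:proofA} we fix $W$ and $w$, and we write
\[
Y=\sqrt X,\qquad S(\alpha)=\sum_{\gamma\in\Gamma}W(\gamma/X)\,w(\gamma)\,e(\alpha\cdot P(\gamma)),\qquad\alpha\in\R^R/\Z^R.
\]
For finitely supported functions $a,b$ on $\OO$, put
\[
B_\alpha(a,b)=\sum_{x,y\in\OO}a(x)\,b(y)\,e(\alpha\cdot P(xy)).
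\]

\begin{lem}\label{lem:bilinear}
There is $C=C(W)$ such that
\[
S(\alpha)\ll\sup_{a,b}|B_\alpha(a,b)|+X^{n^2-n}Y^{-n},
\]
where $a$ and $b$ range over functions bounded by $1$ and supported on $\Gamma_C(Y)$.
\end{lem}

\begin{proof}
We may assume that $X$ is large. If $g\in G$ and $z=g/X\in\supp W$, then $s_n(z)\ll X^{-n}$. After inserting a cutoff we may therefore assume that $s_n<s_{n-1}$ on $\supp W$.

Choose $\Theta\in C_c^\infty(\U)$, $\Theta\ge0$, positive at $E_z$ and at $E_zz$ for every $z\in\supp W$. Put $f(g)=\Theta(g/Y)$. For $z=g/X\in\supp W$ and $E=E_z$, the substitution $h=h(z,Y)u$ gives
\begin{align*}
(f*f)(g)&=\int_Gf(h)f(h^{-1}g)\,dh\\
&=\int_G\Theta\big((E+Y^{-n}(1-E))u\big)\,\Theta\big(u^{-1}(E+Y^n(1-E))z\big)\,du .
\end{align*}
We compare this with
\[
\rho(z)=\int_G\Theta(E_zu)\,\Theta(u^{-1}E_zz)\,du.
\]

In both integrals $u$ is confined to a fixed compact set. Indeed, the first factor bounds $Eu$. The second bounds $u^{-1}E$, because $z$ has a bounded right inverse on the image of $E$. In an orthonormal basis adapted to $E$, this bounds the first $n-1$ rows of $u$ and the first $n-1$ columns of $u^{-1}$. The last column of $u^{-1}$ consists of minors of those rows, so it is bounded too. Thus $u^{-1}$ is bounded, and so is $u$.

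It follows that $\rho$ is smooth and positive near $\supp W$. Since $\|(1-E)z\|=s_n(z)\ll Y^{-2n}$, we also get $(f*f)(g)=\rho(z)+O(Y^{-n})$. Put $W_1=W/\rho$. By \eqref{eq:count}, replacing $W(\gamma/X)$ with $(f*f)(\gamma)W_1(\gamma/X)$ changes $S(\alpha)$ by $O(X^{n^2-n}Y^{-n})$.

Let $\mathcal D$ be a bounded fundamental domain for $\Gamma\backslash G$. Unfolding gives
\[
(f*f)(\gamma)=\int_{\mathcal D}\ \sum_{x,y\in\Gamma,\ xy=\gamma}f(xu)\,f(u^{-1}y)\,du .
\]
Only $x,y\in\Gamma_C(Y)$ contribute, for a suitable $C$. It remains to separate the variables in $W_1(xy/X)\,w(xy)$. The second factor is a finite sum of products of a function of $x$ and a function of $y$. The first is a fixed smooth function of $(x/Y,y/Y)$ on a bounded set. After a cutoff, Fourier inversion writes it as an absolutely convergent integral of such products.
\end{proof}

\section{A Weyl inequality on the lattice}\label{sec:weyl}

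Define the \emph{height} of $\alpha\in\R^R/\Z^R$ by
\[
H=H(\alpha)=\min_{q\ge1}\max\big(q,\,X^k\langle q\alpha\rangle\big).
\]
Dirichlet's theorem gives $H\le2X^{kR/(R+1)}$. Our goal in this section is the following bound.

\begin{prop}\label{prop:weyl}
We have $S(\alpha)\ll X^{n^2-n}H(\alpha)^{-A}$.
\end{prop}

We first bound $B_\alpha$ on all of $\OO$, and then account for the sparsity of $\Gamma$.

\subsection{The singular locus of $P(xy)$}

\begin{lem}\label{lem:linear}
Assume \textup{(L)}, and write $\lambda\cdot P(z)=\tr(\xi z)$ with $\lambda\in\C^R\smallsetminus\{0\}$. Then $\rank\xi\ge n/R$.
\end{lem}

\begin{proof}
The matrix $\xi$ is a nonzero element of $L'\otimes\C$, where $L'\subset D$ is a rational subspace of dimension $R$. Its conjugates under $\mathrm{Aut}(\C)$ lie in $L'\otimes\C$ and have the same rank. The left ideal they generate is nonzero and defined over $\Q$. As $D$ is a division algebra, this ideal is all of $M_n(\C)$. It is generated by at most $R$ of the conjugates, so $n\le R\rank\xi$.
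\end{proof}

\begin{lem}\label{lem:sing}
For $\lambda\in\C^R\smallsetminus\{0\}$, the singular locus of the form $\Phi(x,y)=\lambda\cdot P(xy)$ has codimension at least $41k4^knR^2$.
\end{lem}

\begin{proof}
Let $F=\lambda\cdot P$, and define the matrix $F'(z)$ by $dF_z(h)=\tr(F'(z)h)$. Differentiating $\Phi$ in $y$ shows that $F'(xy)\,x=0$ on $\Sing\Phi$.

In case (L) this reads $\xi x=0$. It has codimension $n\rank\xi\ge n^2/R\ge164nR^2$.

In case (H), let $\sigma\le n^2$ be the codimension of $\Sing F$. Fix $x$ of corank $r$, and consider the cone $Z_x=\{z:F'(z)x=0\}$. On $Z_x$ the matrix $F'(z)$ lies in a fixed space of dimension $rn$. So $\Sing F$ is cut out of $Z_x$ by $rn$ homogeneous equations, and $\dim Z_x\le n^2-\sigma+rn$. The fibers of $y\mapsto xy$ have dimension $rn$, so the admissible $y$ have codimension at least $\sigma-2rn$. Matrices of corank $r$ have codimension $r^2$. Hence $\Sing\Phi$ has codimension at least
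\[
\min_r\big(r^2+\max(0,\sigma-2rn)\big)\ge\frac{\sigma^2}{16n^2},
\]
as one sees by comparing $r$ with $\sigma/4n$. Finally $26^2/16>41$.
\end{proof}

\subsection{The bilinear form on the order}
We use the following result of Birch \cite[Lemma 4.3]{Bi}. Let $\Psi=(\Psi_1,\dots,\Psi_R)$ be integral forms of degree $\nu\ge2$ in $s$ variables. Let $\Delta$ be the codimension of the locus where their Jacobian has rank less than $R$. Let $N\ge1$ and $0<\theta\le1$. Then either
\[
\sum_{\mathbf x\in\Z^s,\ |\mathbf x|\le N/2}e(\alpha\cdot\Psi(\mathbf x))\ll_\varepsilon N^{s-2^{1-\nu}\Delta\theta+\varepsilon},
\]
or there is $1\le q\le N^{R(\nu-1)\theta}$ with $\langle q\alpha\rangle\le N^{-\nu+R(\nu-1)\theta}$.

\begin{lem}\label{lem:norm}
If $a$ and $b$ are supported on elements of $\OO$ of norm $O(Y)$, then
\[
B_\alpha(a,b)\ll\|a\|_2\,\|b\|_2\,Y^{n^2}H^{-10nR}.
\]
\end{lem}

\begin{proof}
Choose $N\asymp Y$, $N\ge Y$, so that both supports lie in the box $|x|\le N/2$. Let $\mathsf M$ be the matrix $e(\alpha\cdot P(xy))$ indexed by this box. Then
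\[
\|\mathsf M\|^4\le\tr\big((\mathsf M\mathsf M^*)^2\big)=\sum_{x,x',y,y'}e\big(\alpha\cdot\Psi(x,x',y,y')\big),
\]
where $\Psi=P(xy)-P(x'y)-P(xy')+P(x'y')$ has degree $\nu=2k$.

The cone $\Sing(\lambda\cdot\Psi)$ meets the subspace $x'=y'=0$ inside $\Sing\Phi$. Its codimension is therefore at least that of $\Sing\Phi$. Letting $\lambda$ vary in $\mathbb P^{R-1}$, Lemma \ref{lem:sing} gives
\[
\Delta\ge41k4^knR^2-(R-1)\ge40k4^knR^2.
\]

The lemma is trivial for bounded $H$. Otherwise define $\theta$ by $N^{R(2k-1)\theta}=H/2$. The Dirichlet bound on $H$ ensures $\theta\le1$. Birch's second alternative would contradict the definition of $H$, because $N^{2k}\ge X^k$. Hence the sum is $\ll N^{4n^2+\varepsilon}H^{-\kappa}$, where
\[
\kappa=\frac{\Delta}{2^{2k-1}R(2k-1)}>40nR .
\]

The factor $N^\varepsilon$ is absorbed if $H\ge N^{1/2}$. For $H<N^{1/2}$ we can reduce to a smaller box, as follows. Write $\alpha=\mathbf a/q+\beta$ with $q\le H$ and $|\beta|\le HX^{-k}/q$. If $H\ge N^{\eta}$ for a fixed $\eta>0$, the factor is again absorbed, by taking $\varepsilon$ small. If $H<N^\eta$, put $N_0=H^{1/\eta}$ and $\alpha_0=\mathbf a/q+(N/N_0)^{2k}\beta$.

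Split the variables into residue classes modulo $q$ and compare with the integral. Both the normalized sum at $(N,\alpha)$ and the one at $(N_0,\alpha_0)$ equal the same product of a complete sum and an integral, up to $O(H/N_0)$. For small $\eta$ this error is $O(H^{-\kappa})$. Moreover $\alpha_0$ has height $\asymp H$ at scale $N_0$, because a fraction different from $\mathbf a/q$ with denominator $O(H)$ is at distance $\gg H^{-2}$ from it. The case already treated applies at scale $N_0$.

In all cases $\|\mathsf M\|^4\ll N^{4n^2}H^{-40nR}$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:weyl}}
Since $n\ge2kA$, we have $Y^{-n}\ll H^{-A}$. By Lemma \ref{lem:bilinear} it suffices to bound $B_\alpha(a,b)$ for $a,b$ bounded by $1$ and supported on $\Gamma_C(Y)$. By \eqref{eq:count}, $\|a\|_1$ and $\|b\|_1$ are $O(Y^{n^2-n})$.

\subsubsection*{In case $H^{A+2}>Y$}
Lemma \ref{lem:norm} gives
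\[
B_\alpha(a,b)\ll X^{n^2-n}\,Y^nH^{-10nR}\ll X^{n^2-n}H^{(R+4)n-10nR},
\]
which is more than enough.

\subsubsection*{In case $H^{A+2}\le Y$}
Write $\alpha=\mathbf a/q+\beta$ with $q\le H$ and $|\beta|\le HX^{-k}$. Put $\tau=H^{A+1}$, so that $q\tau\le Y$. Partition $\OO$ into cubes of side $q\lceil Y/q\tau\rceil\asymp Y/\tau$, and each cube into residue classes modulo $q$. Call the resulting sets \emph{cells}. Each cell has $\asymp(Y/q\tau)^{n^2}$ elements.

Let $\tilde a$ and $\tilde b$ be obtained by averaging $a$ and $b$ over cells. When $x$ and $y$ move within cells meeting $\Gamma_C(Y)$, the value $P(xy)$ is constant modulo $q$ and changes by $O(X^k/\tau)$. So the phase changes by $O(H/\tau)=O(H^{-A})$, and
\[
B_\alpha(a,b)=B_\alpha(\tilde a,\tilde b)+O(X^{n^2-n}H^{-A}).
\]
Lemma \ref{lem:cell} gives $\|\tilde a\|_\infty\ll Y^{-n}(q\tau^2)^n$. Hence
\[
\|\tilde a\|_2^2\le\|\tilde a\|_\infty\|a\|_1\ll Y^{n^2-2n}H^{(2R+7)n}\le Y^{n^2-2n}H^{9nR},
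\]
and the same holds for $\tilde b$. Lemma \ref{lem:norm} now yields $B_\alpha(\tilde a,\tilde b)\ll X^{n^2-n}H^{-nR}$. As $nR\ge A$, the proof is complete.\qed

\section{Proof of Theorem \ref{thm:A}}\label{sec:proofA}

\subsection{Counting in congruence classes}
The next lemma is the standard consequence of mixing, as in \cite{DRS,EM}.

\begin{lem}\label{lem:mix}
There is $0<\delta_0<1$ such that for $q\ge1$, $\gamma_0\in\Gamma$ and $\Psi\in C^1$ supported in $\U_C$,
\[
X^{n-n^2}\sum_{\gamma\in\gamma_0\Gamma(q)}\Psi(\gamma/X)=\frac{\omega(\Psi)}{[\Gamma:\Gamma(q)]}+O\big(\|\Psi\|_{C^1}X^{-\delta_0}\big).
\]
\end{lem}

\begin{proof}
Let $\chi$ be a smooth bump function of integral one on the $\varepsilon$-ball of $G$. Replace $\Psi(\gamma/X)$ by its average $\iint\chi(u)\chi(v)\Psi(u^{-1}\gamma v/X)\,du\,dv$. By \eqref{eq:count}, this changes the left side by $O(\varepsilon\|\Psi\|_{C^1})$.

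The new sum equals $\int_G\Psi(g/X)\langle g\chi_2,\chi_1\rangle\,dg$. Here $\chi_1,\chi_2\in L^2(\Gamma(q)\backslash G)$ are the periodizations of $\chi$ and of $\chi(\gamma_0^{-1}\cdot)$. Since $n\ge3$, matrix coefficients of $G$ decay uniformly \cite{Oh}. Thus
\[
\langle g\chi_2,\chi_1\rangle=[\Gamma:\Gamma(q)]^{-1}+O(\varepsilon^{-c_1}\|g\|^{-c_2}),
\]
with $c_1,c_2>0$ depending only on $n$. Apply \eqref{eq:scale} and take $\varepsilon$ to be a small negative power of $X$.
\end{proof}

For $\mathbf a\in\Z^R$ with $\gcd(\mathbf a,q)=1$, and for $\theta\in\R^R$, put
\[
S_q(\mathbf a)=\int_{\widehat\Gamma}w\,e(\mathbf a\cdot P/q)\,dm_f,\qquad I(\theta)=\int_\V W\,e(\theta\cdot P)\,d\omega .
\]
These are the Fourier transforms of $P_*(w\,m_f)$ and $P_*(W\omega)$. Suppose that $w$ is constant on cosets of $\Gamma(q_0)$, and split $\Gamma$ into cosets of $\Gamma(qq_0)$. Lemma \ref{lem:mix} and strong approximation give
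\begin{equation}\label{eq:major}
X^{n-n^2}S\big(\mathbf a/q+\theta X^{-k}\big)=S_q(\mathbf a)I(\theta)+O\big(q^{n^2}(1+|\theta|)X^{-\delta_0}\big).
\end{equation}

\subsection{The local densities}
Fix $\mathbf a,q,\theta$ and let $X\to\infty$. The height of $\mathbf a/q+\theta X^{-k}$ is eventually $q\max(1,|\theta|)$. Comparing \eqref{eq:major} with Proposition \ref{prop:weyl}, we obtain
\begin{equation}\label{eq:local}
S_q(\mathbf a)I(\theta)\ll\big(q\max(1,|\theta|)\big)^{-A}.
\end{equation}
Taking $w=1$ and $q=1$ gives $I(\theta)\ll\max(1,|\theta|)^{-A}$. Taking $\theta=0$ and any $W$ with $\omega(W)\ne0$ gives $S_q(\mathbf a)\ll q^{-A}$.

Since $A=R+2$, both Fourier transforms are integrable. The densities therefore exist, are continuous, and equal
\[
\J_W(t)=\int_{\R^R}I(\theta)e(-\theta\cdot t)\,d\theta,\qquad
\SSS_w(T)=\sum_{q\ge1}\ \sum_{\substack{\mathbf a\bmod q\\ \gcd(\mathbf a,q)=1}}S_q(\mathbf a)e(-\mathbf a\cdot T/q).
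\]
For $w=1$ the measure $P_*m_f$ is a product, so the series factors as $\prod_p\sigma_p$. Here $\sigma_p-1\ll\sum_{j\ge1}p^{j(R-A)}\ll p^{-2}$.

\subsection{Concluding the proof}
The sum in the theorem is $\int S(\alpha)e(-\alpha\cdot T)\,d\alpha$, taken over $\R^R/\Z^R$. The set $\{H\le h\}$ has measure $O(h^{R+1}X^{-kR})$. Put $\eta=\delta_0/(n^2+R+3)$. By Proposition \ref{prop:weyl} and a dyadic decomposition, the region $H>X^\eta$ contributes $O(X^{n^2-n-kR-\eta})$.

For large $X$, the region $H\le X^\eta$ is the disjoint union of the boxes
\[
\alpha=\mathbf a/q+\theta X^{-k},\qquad q\max(1,|\theta|)\le X^\eta,\quad\gcd(\mathbf a,q)=1.
\]
On these we insert \eqref{eq:major}. Its error term contributes
\[
\ll X^{n^2-n-kR}\,X^{\eta(n^2+R+2)-\delta_0}=X^{n^2-n-kR-\eta}.
\]
By \eqref{eq:local}, removing the restriction on $q$ and $\theta$ in the main term costs the same amount. What remains is $X^{n^2-n-kR}\J_W(T/X^k)\SSS_w(T)$. This proves Theorem \ref{thm:A} with $\delta=\eta$.\qed

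\section{Proof of Theorem \ref{thm:B}}\label{sec:proofB}

We use the notation of Section \ref{subsec:hecke}, and we assume throughout that $p$ is large in terms of the fixed data and $c$.

Let $\widetilde\G$ be the simply connected cover of $\G$; it acts through its map to $\G$. Fix a prime $r$ at which $\G$ splits, and put $\mathcal S=\{\infty,r\}$. Define
\[
\Gamma_{\mathcal S}=\{\gamma\in\widetilde\G(\Q):g_v^{-1}\gamma g_v\in\K_v\text{ for all }v\notin\mathcal S\}.
\]
This group is finitely generated and Zariski dense, and it reduces onto $\widetilde\G(\F_p)$ \cite{PR}.

Fix a finite symmetric generating set $\Sigma\ni1$, and let $\mu_s$ be the law of a product of $s$ independent uniform elements of $\Sigma$. By the theorem of Salehi Golsefidy and Varj\'u \cite{SV}, the Cayley graphs of the groups $\widetilde\G(\F_p)$ with respect to $\Sigma$ are expanders.

The group $\widetilde\G(\F_p)$ is generated by elements of order $p$, so its proper subgroups have index at least $p$. Consequently there is $\lambda<1$, independent of $p$, such that
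\begin{equation}\label{eq:escape}
\mu_s\{\gamma:\gamma\bmod p\in hJ\}\le\lambda^s+1/p
\end{equation}
for every coset $hJ$ of a proper subgroup $J<\widetilde\G(\F_p)$.

\subsection{Moments of translates of a trace function}

\begin{lem}\label{lem:moment}
Let $m\ge1$, and let $b$ be a function on $\Gamma_{\mathcal S}$ with $|b|\le1$. Then
\[
\frac1{|\Y(\F_p)|}\sum_{y\in\Y(\F_p)}\Big|\sum_\gamma\mu_s(\gamma)\,b(\gamma)\,t(\gamma^{-1}y)\Big|^{2m}\ll_{m,c}\lambda^{ms}+p^{-1/2}.
\]
\end{lem}

\begin{proof}
Over $\overline\F_p$ the variety $\Y$ is smooth, projective and rational, hence simply connected. By purity of the branch locus, the geometrically nontrivial sheaf $\FF$ is ramified along some irreducible divisor $Z\subset\Y\smallsetminus U$, defined over $\overline\F_p$.

The stabilizer of $Z$ in $\widetilde\G(\F_p)$ is a proper subgroup. To see this, fix a point $y$ of $Z$. The elements of $\widetilde\G$ that move $y$ into the hypersurface of Definition \ref{def:trace} form a proper closed subset of bounded degree. It has $O(p^{\dim\G-1})$ points over $\F_p$, so it cannot contain $\widetilde\G(\F_p)$.

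Expand the moment as an average over independent $\gamma_1,\dots,\gamma_{2m}$ with law $\mu_s$. Let $\FF_i$ be the translate of $\FF$ by $\gamma_i$ for $i\le m$, and the dual of that translate for $i>m$. The inner sum over $y$ is the sum of the trace function of $\bigotimes_i\FF_i$ over $U'=\bigcap_i\gamma_iU$.

Call the tuple \emph{good} if, for some $i$, the divisor $\gamma_iZ$ is contained in none of the sets $\gamma_j(\Y\smallsetminus U)$ with $j\ne i$. In that case $\FF_i$ is ramified along $\gamma_iZ$ and $\bigotimes_{j\ne i}\FF_j$ is not. As $\FF_i$ is geometrically irreducible, it has no nonzero geometric homomorphism to the dual of that product. So the top compactly supported cohomology of $\bigotimes_i\FF_i$ on $U'$ vanishes.

Complexity is preserved by the linear action of $\widetilde\G$. It stays bounded under duals and tensor products, and it bounds the sum of the Betti numbers \cite{QST}. Deligne's theorem \cite{De} therefore shows that a good tuple contributes $O(p^{-1/2})$.

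If the tuple is not good, choose for each $i$ an index $j(i)\ne i$ with $\gamma_iZ\subset\gamma_{j(i)}(\Y\smallsetminus U)$. The set $\Y\smallsetminus U$ has $O(1)$ divisorial components. So, given $\gamma_{j(i)}$, the element $\gamma_i$ lies in $O(1)$ cosets of the stabilizer of $Z$.

The map $i\mapsto j(i)$ has at most $m$ cycles. Deleting one arrow from each cycle leaves a rooted forest with at least $m$ arrows. Revealing the $\gamma_i$ from the roots outward and applying \eqref{eq:escape}, we find that such tuples have probability $O((\lambda^s+1/p)^m)$. Each contributes $O(1)$.
\end{proof}

\subsection{Itineraries of Hecke points}
The group $\G(\R)\times\G(\Q_r)$ acts on the right on
\[
\X_{\mathcal S}=\G(\Q)\backslash\G(\A)/\textstyle\prod_{v\notin\mathcal S}\K_v.
\]
We lift $\varphi$ to this space, where it still has compact support. For $\gamma\in\Gamma_{\mathcal S}$, let $\iota(\gamma)$ be the $\mathcal S$-component of $g^{-1}\gamma g$. We may assume that $|\varphi|\le1$.

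\begin{lem}\label{lem:patterns}
There is $C_0$, independent of $\varphi$, with the following property. For each $s$ there is a set $\mathcal B$ of $O(e^{C_0s})$ functions on $\Sigma^s$, bounded by $1$, such that for every $z\in\X_{\mathcal S}$ the function $\gamma\mapsto\varphi(z\iota(\gamma))$ is uniformly within $O(e^{-s})$ of a member of $\mathcal B$.
\end{lem}

\begin{proof}
Let $\Omega$ be the product of the ball of radius $e^{-C_1s}$ in $\G(\R)$ and the principal congruence subgroup of level $r^{C_1s}$ in $\K_r$. If the integer $C_1$ is large, conjugation by any element of $\iota(\Sigma^{2s})$ carries $\Omega$ into the product of a ball of radius $O(e^{-s})$ and $\K_r$. Cover $\supp\varphi$ by $O(e^{C_2s})$ sets $z_i\Omega$.

If the function attached to $z$ is not identically zero, then $z\iota(\gamma_0)\in z_i\Omega$ for some $i$ and some $\gamma_0\in\Sigma^s$. It is then within $O(e^{-s})$ of $\gamma\mapsto\varphi(z_i\iota(\gamma_0^{-1}\gamma))$. Let $\mathcal B$ consist of these functions and zero.
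\end{proof}

\subsection{Concluding the proof}
For $u\in\K_p$, let $z_u$ be the class of $gua$ in $\X_{\mathcal S}$. Multiplying on the left by $\gamma\in\Gamma_{\mathcal S}$ and comparing components shows that $z_{\gamma^{-1}u}=z_u\iota(\gamma)$, where $\gamma^{-1}u$ is formed in $\K_p$. By invariance of Haar measure, the integral in the theorem equals
\[
\int_{\K_p}\sum_\gamma\mu_s(\gamma)\,\varphi(z_u\iota(\gamma))\,t(\gamma^{-1}u\mathbf P)\,du .
\]
By Lemma \ref{lem:patterns}, its absolute value is at most
\[
O(e^{-s})+\frac1{|\Y(\F_p)|}\sum_y\max_{b\in\mathcal B}\Big|\sum_\gamma\mu_s(\gamma)\,b(\gamma)\,t(\gamma^{-1}y)\Big|.
\]
Apply H\"older's inequality, and bound the maximum of the $2m$-th powers by their sum over $\mathcal B$. By Lemma \ref{lem:moment}, the second term is
\[
\ll\big(e^{C_0s}(\lambda^{ms}+p^{-1/2})\big)^{1/2m}.
\]
Choose $m$ with $\lambda^m\le e^{-C_0-1}$, and take $s=\lfloor\log p/(2C_0+2)\rfloor$. The total is $O(e^{-s/2m})$. This proves Theorem \ref{thm:B} with $\delta=1/(4m(C_0+1))$.\qed

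\end{document}
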